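\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand\PLoI{\mathrm{PL}_+ I}
\newcommand\Diff{\mathrm{Diff}_+}
\newcommand\bv{\mathrm{bv}}
\newcommand\id{\mathrm{id}}
\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\T{\mathbf{T}}
\newcommand\gen[1]{\langle #1 \rangle}

\title[Transcendental critical regularity]
{Finitely presented subgroups of $\PLoI$\\ with transcendental critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly how smoothly the irrational slope Thompson group $F_\lambda$
can act on a one-manifold when $\lambda$ is a Pisot number.
If $\rho$ is the largest modulus of another conjugate of $\lambda$, then $F_\lambda$ has a faithful
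$C^{1+\alpha}$ action precisely when $\lambda^\alpha \rho < 1$.
It follows that there are finitely presented groups whose critical regularity is transcendental,
and that such values are dense in $[1,2]$.

We also show that a subgroup of $\PLoI$ which contains an $F$-obstruction, in the sense of Hyde and Moore,
has no faithful $C^2$ action on the interval.
No arithmetic condition on the rotation number is needed.
The exponent $2$ is optimal: Cleary's golden ratio group acts faithfully in class $C^r$ for every $r<2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers the following question:
\emph{Can the critical regularity of a finitely presented group be irrational?}
Let $M$ be the interval $I := [0,1]$, the line, or the circle.
The \emph{critical regularity} of a group on $M$ is the supremum of the real numbers $r \geq 1$ for which it embeds into
$\Diff^r M$, the group of orientation preserving $C^r$ diffeomorphisms.

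Kim and Koberda \cite{KK} proved that on the interval and the circle every $r \geq 1$ is the critical regularity of a finitely generated group
(see also \cite{MannWolff}).
Finitely presented groups can realize only countably many values, and the problem is to find out which;
see \cite{KK,KKbook} for background.
Exact values are known for the Heisenberg group \cite{CJN}, for the unitriangular $4 \times 4$ integer matrices \cite{JNR}
and, by recent work of Escayola and Kleptsyn \cite{EK}, for all finitely generated torsion free nilpotent groups.
As far as we know, every finite value computed so far for a finitely presented group is rational.
We will find transcendental values inside $\PLoI$, the group of orientation preserving piecewise linear homeomorphisms of $I$.

\subsection{Groups with Pisot slopes}

For $\lambda > 1$, let $F_\lambda$ be the group of elements of $\PLoI$ with slopes in $\gen{\lambda}$ and
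breakpoints in $\Z[\lambda^{\pm 1}]$.
Thus $F_2$ is Thompson's group $F$, and if $\tau$ is the golden ratio then $F_\tau$ is Cleary's group \cite{Cleary}.
Ghys and Sergiescu \cite{GS} showed that $F$ acts faithfully by $C^\infty$ diffeomorphisms.

Suppose that $\lambda$ is an irrational \emph{Pisot number}, that is, an algebraic integer greater than $1$ whose other conjugates
lie in the open unit disk.
Let $\rho$ be the largest modulus of these conjugates and set
$$
\alpha_\lambda := \frac{\log (1/\rho)}{\log \lambda}.
$$
The norm of $\lambda$ is a nonzero integer, so $\lambda \rho \geq 1$ and $0 < \alpha_\lambda \leq 1$.
For $0 < \alpha \leq 1$, a diffeomorphism is of class $C^{1+\alpha}$ if its derivative is locally $\alpha$-H\"older;
for $\alpha = 1$ this means locally Lipschitz.

\begin{thm} \label{main}
Suppose that $\lambda$ is an irrational Pisot number and $0 < \alpha \leq 1$.
Then $F_\lambda$ has a faithful action on $M$ by orientation preserving $C^{1+\alpha}$ diffeomorphisms if and only if $\alpha < \alpha_\lambda$.
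In particular the critical regularity of $F_\lambda$ on the interval, the line and the circle is $1+\alpha_\lambda$, and it is not attained.
\end{thm}

\subsection{$F$-obstructions and differentiability}

Our starting point is an idea of Hyde and Moore \cite{HM}:
two maps of an interval which commute at a single point determine a homeomorphism of a circle,
and its dynamics constrain every other action of the group.
Suppose that $f,g \in \PLoI$ and
\begin{equation} \label{pair}
s < f(s) \leq g(s) < fg(s) = gf(s).
\end{equation}
Regard $[s,g(s))$ as a circle and define a homeomorphism $R$ of it by $R(x) := f(x)$ if $f(x) < g(s)$ and $R(x) := g^{-1}f(x)$ otherwise.
The pair $(f,g)$ is an \emph{$F$-obstruction} if, for some such $s$, the rotation number of $R$ is irrational.
(The definition in \cite{HM} also admits the inverses of such pairs, which generate the same groups.)
Hyde and Moore proved that a group containing an $F$-obstruction does not embed into $F$.
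We replace $F$ by the much larger group $\Diff^{1+\bv} I$ of $C^1$ diffeomorphisms whose derivative has bounded variation.

\begin{thm} \label{obstruction}
If $G \leq \PLoI$ contains an $F$-obstruction, then $G$ does not embed into $\Diff^{1+\bv} I$.
In particular, $G$ has no faithful $C^2$ action on $I$.
\end{thm}

The closest earlier result is due to Triestino \cite{Triestino}.
He combined the circle maps of Hyde and Moore with Herman--Yoccoz theory to exclude sufficiently regular actions of a class of piecewise linear groups.
Stein's groups, whose slope groups are not cyclic, were treated by Liousse \cite{Liousse},
by Bonatti, Lodha and Triestino \cite{BLT}, and by Brum, Matte Bon, Rivas and Triestino \cite{BMRT},
who exclude $C^r$ actions for all $r>1$.

The argument for Theorem \ref{obstruction} gives the upper bound in Theorem \ref{main} when $\alpha_\lambda = 1$.
When $\alpha_\lambda < 1$, one circle map does not detect the exponent.
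We then use all the commuting local translations in $F_\lambda$ at once.
The circle becomes a torus, and the irrational rotation becomes the linear flow in the direction which $\lambda$ contracts most slowly.

Several ingredients have well known sources.
Smoothing by means of a neutral fixed point comes from \cite{GS}.
The map of the torus used in Section \ref{smoothing:sec} is modeled on the almost Anosov maps of Hu and Young \cite{HuYoung},
and the estimate for its holonomy is a bunching argument in the style of Hirsch and Pugh \cite{HirschPugh}.
Bounding H\"older distortion on average is a technique of Deroin, Kleptsyn and Navas \cite{DKN}.
Finally, we rely on the $C^1$ rigidity theorem of \cite{BMRT}.

\subsection{Corollaries}

The first corollary answers the opening question.

\begin{cor} \label{transcendental}
Suppose that $2 \leq a \leq b$ are integers and $\lambda$ is the positive solution to $\lambda^2 = b\lambda + a$.
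Then $F_\lambda$ is finitely presented and its critical regularity on $M$ is the transcendental number $2 - \log_\lambda a$.
These numbers are dense in $[1,2]$.
\end{cor}

\noindent
For example, the critical regularity of $F_{1+\sqrt{3}}$ is
$$
2 - \frac{\log 2}{\log (1+\sqrt{3})} = 1.3103\ldots .
$$

\begin{cor} \label{cleary}
Cleary's group $F_\tau$ embeds into $\Diff^r M$ for every $r<2$, but not into $\Diff^2 M$.
\end{cor}

\begin{cor} \label{translate}
If $0 < \xi < 1$ is irrational, then the group generated by $F$ and its conjugate by $t \mapsto t-\xi$ has no faithful $C^2$ action on $I$.
\end{cor}

Our method produces no values greater than $2$, and we do not know whether a finitely presented group can have irrational critical regularity in that range.

Section \ref{prelim:sec} collects the results which we quote and draws some first consequences.
Theorem \ref{obstruction} is proved in Section \ref{obstruction:sec}.
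The two halves of Theorem \ref{main} occupy Sections \ref{smoothing:sec} and \ref{rigidity:sec},
and the corollaries are derived in Section \ref{examples:sec}.

\section{Preliminaries} \label{prelim:sec}

Maps act on the left, and all actions preserve orientation.
The \emph{support} of a map or a group is the set of points which it moves, and an \emph{orbital} is a component of the support.

A group $G$ of homeomorphisms of an open interval $J$ is \emph{locally moving} if, for each open interval $U \subseteq J$,
the elements supported in $U$ have no common fixed point in $U$.
In this case the elements supported on one side of a point $c$ can move any point on that side arbitrarily close to $c$.
Hence all orbits are dense, and a compact interval can be mapped into any of its open subintervals.

Let $G_c$ consist of the elements whose support has compact closure in $J$, and set $G^\circ := [G_c,G_c]$.
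Suppose that $h \in G_c$ and $Q$ is a compact interval containing the support of $h$.
If $U \supseteq Q$ is an open interval, then some $k \in G_c$ supported in $U$ moves $Q$ off itself.
The commutator $hkh^{-1}k^{-1} \in G^\circ$ is supported in $U$ and agrees with $h$ on $Q$.
In particular $G^\circ$ is locally moving.

\begin{thm}[{\cite[\S 1.1]{BMRT}}] \label{BMRT}
Suppose that $G$ is locally moving on $J$.
Then $G^\circ$ is simple and is contained in every nontrivial normal subgroup of $G$.
Every $C^1$ action of $G$ on $\R$ without a global fixed point is semiconjugate either to the action on $J$
or to an action which factors through $G/G^\circ$.
\end{thm}

\begin{lem} \label{semiconj}
Suppose that $G \leq \PLoI$ is locally moving on its support $J$ and $S := G^\circ$.
Let $\phi$ be a nontrivial $C^1$ action of $S$ on $M$ and let $Y$ be an orbital of $\phi(S)$.
\begin{enumerate}
\item $Y$ is an open interval, and there is a continuous monotone $S$-equivariant surjection $\psi : Y \to J$.
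\item \label{unique} Two such maps which are monotone in the same direction are equal.
\item \label{finite} If $M = I$, then $\phi(S)$ has finitely many orbitals.
\end{enumerate}
\end{lem}

\begin{proof}
The group $S$ has no nonabelian free subgroup \cite{BrinSquier}.
So if $M$ is the circle, $\phi(S)$ preserves a probability measure by Margulis's theorem \cite{Margulis}.
The rotation number is then a homomorphism on $S$.
It is trivial because $S$ is perfect, and so $\phi(S)$ has a global fixed point.
Thus $Y$ is an open interval in every case.
Since $S^\circ = S$, Theorem \ref{BMRT} gives a monotone equivariant map $\psi : Y \to J$.
Its image is dense, so it is continuous and onto.

Suppose that $\psi_0$ and $\psi_1$ are as in (\ref{unique}) and $\psi_0(y) \ne \psi_1(y)$.
Some $h \in S$ moves these two points in opposite directions.
Then $\phi(h)$ moves $y$ both to the left and to the right, which is absurd.

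For (\ref{finite}), fix a compact interval $Q \subseteq J$ and $h_0,h_1 \in S$ such that $h_0(Q)$ and $h_1(Q)$ are disjoint subsets of $Q$.
In each orbital $Y$, one of the maps $\phi(h_i)$ shrinks $\psi^{-1}(Q)$ to at most half of its length, and so has derivative at most $1/2$ somewhere in $Y$.
As it preserves $Y$, it also has derivative $1$ somewhere in $Y$.
Uniform continuity of the two derivatives now bounds the length of $Y$ from below.
\end{proof}

After reflecting $Y$ if necessary, we will always take $\psi$ to be nondecreasing.
Its fibers are compact intervals.
Both nonexistence proofs end by contradicting the next lemma.

\begin{lem} \label{corner}
In the setting of Lemma \ref{semiconj}, suppose that $\psi$ is injective over an open interval $V \subseteq J$.
Then there are $z \in V$, $p \in S$ and $\kappa > 1$ such that $p(x) = z + \kappa(x-z)$ for $x \geq z$ near $z$,
while $\phi(p)$ has derivative $1$ at $\psi^{-1}(z)$.
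We may take $\kappa$ to be arbitrarily large.
\end{lem}

\begin{proof}
Let $p \ne 1$ have support with closure in $V$, and let $z$ be the infimum of its support.
Replacing $p$ by a suitable positive or negative power makes its slope to the right of $z$ as large as we like.
Since $\phi(p)$ is the identity just to the left of $\psi^{-1}(z)$, its derivative at that point is $1$.
\end{proof}

We will use the following form of Denjoy's theorem.

\begin{thm}[{\cite[Chapter VI]{Herman}}] \label{denjoy}
Suppose that $R$ is a circle homeomorphism with irrational rotation number, that $R$ is $C^1$ off a finite set, and that $\log R'$ has bounded variation.
Then $R$ is topologically conjugate to a rotation.
Moreover, if $q_n$ $(n \geq 0)$ are the denominators of the convergents of the rotation number, then the functions $\log (R^{q_n})'$ are uniformly bounded.
\end{thm}

Lastly, we need two results of Hyde and Moore.
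An orbital $J$ of $G \leq \PLoI$ is \emph{resolvable} if the traces on $J$ of the supports of elements of $G$ form a base for its topology.
This implies that the restriction $G|_J$ is locally moving.

\begin{thm}[{\cite[\S\S 4--5]{HM}}] \label{HM}
\leavevmode
\begin{enumerate}
\item If $s$ witnesses that $(f,g)$ is an $F$-obstruction, then the orbital of $\gen{f,g}$ containing $s$ is resolvable.
\item Suppose that $J$ is a resolvable orbital of $G \leq \PLoI$ and that $K_i$ $(i<n)$ are orbitals, none of which admits a monotone $G$-equivariant surjection onto $J$.
Then some element of $G$ is nontrivial on $J$ and trivial on every $K_i$.
\end{enumerate}
\end{thm}

\section{$F$-obstructions cannot be smoothed} \label{obstruction:sec}

In this section $s$ witnesses that $(f,g)$ is an $F$-obstruction, $R$ is the associated circle map,
and $J$ is an open interval which contains $s$ and is invariant under $f$ and $g$.

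\begin{lem} \label{lift}
Suppose that $\tilde f$ and $\tilde g$ are homeomorphisms of an open interval $Y$ which are either piecewise linear or locally of class $C^{1+\bv}$.
Let $\psi : Y \to J$ be a nondecreasing surjection with $\psi \tilde f = f \psi$ and $\psi \tilde g = g \psi$.
Then $\psi$ is injective over $[s,g(s))$, and it conjugates a circle map $\tilde R$ satisfying the hypotheses of Theorem \ref{denjoy} to $R$.
\end{lem}

\begin{proof}
Set $\tilde s := \min \psi^{-1}(s)$.
The maps $\tilde f$ and $\tilde g$ permute the minima of the fibers of $\psi$, so (\ref{pair}) holds for $\tilde f$, $\tilde g$ and $\tilde s$.
Let $\tilde R$ be the resulting map of the circle $[\tilde s,\tilde g(\tilde s)) = \psi^{-1}[s,g(s))$.
Since $\psi$ semiconjugates $\tilde R$ to $R$, the two maps have the same rotation number, and Theorem \ref{denjoy} applies to $\tilde R$.
A nondegenerate fiber of $\psi$ would be a wandering interval for $\tilde R$, so there is none.
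\end{proof}

\begin{prop} \label{no_bv}
Suppose that $S$, $\phi$ and $\psi : Y \to J$ are as in Lemma \ref{semiconj}.
Then there are no diffeomorphisms $\tilde f$ and $\tilde g$ of $Y$, locally of class $C^{1+\bv}$, with $\psi \tilde f = f \psi$ and $\psi \tilde g = g \psi$.
\end{prop}

\begin{proof}
Suppose that there are, and let $\tilde R$ be given by Lemma \ref{lift}.
For $x \in (s,g(s))$ write $\tilde x := \psi^{-1}(x)$.
By Theorem \ref{denjoy} there is a $C$ such that the derivatives of all the maps $R^{q_n}$ and $\tilde R^{q_n}$ lie between $1/C$ and $C$.
Apply Lemma \ref{corner} to $V := (s,g(s))$ to obtain $z$, $p$ and $\kappa \geq 1+C$.

Set $x_n := R^{q_n}(z)$ and $y_n := R^{2q_n}(z)$.
Both sequences converge to $z$, and $z < x_n < y_n$ for all large $n$ of one parity.
For these $n$, the map $R^{q_n}$ sends $[z,x_n]$ onto $[x_n,y_n]$.
Therefore $y_n - x_n \leq C(x_n - z)$, which gives $y_n \leq p(x_n)$ when $n$ is large.
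This inequality is preserved by $\psi^{-1}$, and $\phi(p)$ has derivative $1$ at its fixed point $\tilde z$.
Hence
$$
\tilde y_n - \tilde x_n \leq \phi(p)(\tilde x_n) - \tilde x_n = o(\tilde x_n - \tilde z).
$$
But $\tilde R^{q_n}$ sends $[\tilde z,\tilde x_n]$ onto $[\tilde x_n,\tilde y_n]$, so $\tilde y_n - \tilde x_n \geq (\tilde x_n - \tilde z)/C$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
We may assume that $G = \gen{f,g}$.
Let $J$ be its orbital containing $s$.
By Theorem \ref{HM}, $G|_J$ is locally moving.

We first find a copy of $(G|_J)^\circ$ inside $G$.
Suppose that an orbital $K$ of $G$ admits a monotone equivariant surjection onto $J$.
By Lemma \ref{lift} this map is injective over $[s,g(s))$.
Every orbit in $J$ meets that interval, so the map is a homeomorphism.
Let $N$ be the normal subgroup of $G$ which fixes pointwise each of the finitely many orbitals admitting no such surjection.
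We have just seen that $N$ acts faithfully on $J$, and $N$ is nontrivial by Theorem \ref{HM}.
So by Theorem \ref{BMRT}, $N$ contains a subgroup $S$, normal in $G$, which restricts isomorphically onto $(G|_J)^\circ$.

Now suppose that $\phi : G \to \Diff^{1+\bv} I$ is an embedding, and let $Y$ and $\psi$ be given by Lemma \ref{semiconj}.
The group $\phi(G)$ permutes the finitely many orbitals of $\phi(S)$ and preserves their order, so it preserves $Y$.
For $h \in G$, the map $h^{-1} \psi \phi(h)$ is nondecreasing and $S$-equivariant, and therefore equals $\psi$.
Thus $\tilde f := \phi(f)$ and $\tilde g := \phi(g)$ contradict Proposition \ref{no_bv}.
\end{proof}

\section{Smoothing below the critical exponent} \label{smoothing:sec}

For this section and the next, fix an irrational Pisot number $\lambda$ and set $A := \Z[\lambda^{\pm 1}]$.
Write $\Q(\lambda) \otimes \R = \R \times E$.
Here $E$ is a product of copies of $\R$ and $\C$, one for each of the other archimedean places, and carries the maximum norm.
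We identify $v \in \Q(\lambda)$ with its image $(v,v') \in \R \times E$.
Every nonzero ideal of $\Z[\lambda]$ is then a lattice.
Multiplication by $\lambda$ takes the form $(x,y) \mapsto (\lambda x, Ly)$, where $\|Ly\| \leq \rho \|y\|$.

\begin{prop} \label{smoothing}
If $0 < \alpha < \alpha_\lambda$, then there is an increasing homeomorphism $\pi$ of $\R$ with the following properties.
If $\gamma(x) = \lambda^k x + a$ with $k \in \Z$ and $a \in A$, then $\pi^{-1} \gamma \pi$ is a $C^{1+\alpha}$ diffeomorphism.
If moreover $\gamma$ fixes $c \in A$, then $\pi^{-1} \gamma \pi$ has derivative $1$ at $\pi^{-1}(c)$.
\end{prop}

Fix $\epsilon > 0$ with $\rho (\lambda+\epsilon)^\alpha < 1$.
We will perturb multiplication by $\lambda$ so that its fixed point becomes neutral.
Let $u : \R \times E \to \R$ be a smooth $\Z[\lambda]$-periodic function such that $u(0,0) = 0$ and
$$
1-\lambda \leq \partial_x u \leq \epsilon,
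$$
with equality on the left exactly at the lattice points.
To obtain $u$, periodize a function $\theta(x)\chi(y)$ supported in a small box about the origin.
Here $0 \leq \chi \leq 1$ with $\chi = 1$ only at $0$, while $\theta(0) = 0$, $\theta'(0) = 1-\lambda$ and $1-\lambda < \theta' \leq \epsilon$ elsewhere.

For $y \in E$ define
$$
g_y(x) := \lambda x + u(x,y) \qquad \textrm{and} \qquad g_y^n := g_{L^{n-1}y} \circ \cdots \circ g_{Ly} \circ g_y .
$$
Each $g_y$ is a diffeomorphism of $\R$ with $1 \leq g_y' \leq \lambda + \epsilon$.

\begin{lem} \label{holonomy}
For $y,z \in E$, the maps $H^n_{y,z} := (g^n_z)^{-1} \circ g^n_y$ converge uniformly to a $C^{1+\alpha}$ diffeomorphism $H_{y,z}$.
\end{lem}

\begin{proof}
Write $y_k := L^k y$ and $z_k := L^k z$.
The inverses of the maps $g_y$ are $1$-Lipschitz, and $|g_{y_n} - g_{z_n}| \leq C \rho^n \|y-z\|$.
Hence $|H^{n+1}_{y,z} - H^n_{y,z}| \leq C\rho^n \|y-z\|$.
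So the limit exists and, for a constant independent of $n$, $y$ and $z$,
\begin{equation} \label{C0}
|H^n_{y,z} - \id| \leq C\|y-z\|.
\end{equation}

The function $\ell(x,y) := \log g_y'(x)$ is smooth and periodic, so all of its derivatives are bounded.
We have $g^k_z \circ H^n_{y,z} = H^{n-k}_{y_k,z_k} \circ g^k_y$, and the chain rule gives
$$
\log (H^n_{y,z})'(x) = \sum_{k<n} \Big( \ell \big(g^k_y(x),y_k \big) - \ell \big(H^{n-k}_{y_k,z_k}(g^k_y(x)),z_k \big) \Big).
$$
By (\ref{C0}) the $k$th term is at most $C\rho^k \|y-z\|$ in absolute value, and it converges uniformly as $n \to \infty$.
Therefore $H_{y,z}$ is a $C^1$ diffeomorphism with $|\log H_{y,z}'| \leq C \|y-z\|$, and
$$
\log H'_{y,z} = \sum_{k \geq 0} b_k \circ g^k_y, \qquad \textrm{where } b_k(x) := \ell(x,y_k) - \ell(H_{y_k,z_k}(x),z_k).
$$

Now fix $y$ and $z$.
The bounds just proved, applied to $y_k$ and $z_k$, show that $H_{y_k,z_k} - \id$ and its derivative are $O(\rho^k)$.
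Hence $b_k$ and $b_k'$ are both $O(\rho^k)$, and so is the $\alpha$-H\"older constant of $b_k$.
Since $g^k_y$ is $(\lambda+\epsilon)^k$-Lipschitz, the $\alpha$-H\"older constant of $b_k \circ g^k_y$ is $O(\rho^k (\lambda+\epsilon)^{k\alpha})$.
These constants are summable by the choice of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smoothing}]
Since $u$ is bounded, the limit $\pi_y := \lim_n \lambda^{-n} g^n_y$ exists uniformly, and $|\pi_y - \id|$ is bounded independently of $y$.
Thus $\pi_y$ is continuous, nondecreasing and onto.
For $v \in \Z[\lambda]$ we have
$$
\pi_{Ly} \circ g_y = \lambda \pi_y, \qquad \pi_z \circ H_{y,z} = \pi_y, \qquad \pi_{y+v'}(x+v) = \pi_y(x) + v.
$$
The first identity is immediate.
The second holds because $g^n_z \circ H_{y,z} = H_{L^ny,L^nz} \circ g^n_y$ stays within a bounded distance of $g^n_y$.
The third follows from $g^n_{y+v'}(x+v) = g^n_y(x) + \lambda^n v$.

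We claim that $\pi := \pi_0$ is injective.
For $\delta > 0$, the function $g_y(x+\delta) - g_y(x) - \delta$ of $(x,y)$ is continuous, periodic and positive, so it is bounded below by some $c > 0$.
Since $g_0' \geq 1$, the map $g_0$ lengthens every interval of length at least $\delta$ by at least $c$.
So the iterates of a nondegenerate interval under $g_0$ have unbounded length.
On the other hand $\pi \circ g_0^n = \lambda^n \pi$ and $\pi - \id$ is bounded, so the iterates of a fiber of $\pi$ have bounded length.
This proves the claim.

The three identities now say that
$$
\pi^{-1}(\lambda \pi(x)) = g_0(x) \qquad \textrm{and} \qquad \pi^{-1}(\pi(x)+v) = H_{v',0}(x+v).
$$
Multiplication by $\lambda$ and translations by $\Z[\lambda]$ generate the group of all the maps $\gamma$ in the statement, so the first assertion follows from Lemma \ref{holonomy}.
If $\gamma$ fixes $c \in A$, then translation by $c$ conjugates it to a power of multiplication by $\lambda$.
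The second assertion follows, since $\pi(0) = 0$ and $g_0'(0) = 1$.
\end{proof}

This proves the existence half of Theorem \ref{main}.
Indeed, extend $h \in F_\lambda$ to $\R$ by the identity.
Its affine pieces are maps $\gamma$ as in Proposition \ref{smoothing}.
If $\gamma_-$ and $\gamma_+$ are the pieces which meet at a breakpoint $c$, then $\gamma_-^{-1}\gamma_+$ fixes $c \in A$.
So the one-sided derivatives of $\pi^{-1} h \pi$ agree at $\pi^{-1}(c)$, and $\pi^{-1} h \pi$ is of class $C^{1+\alpha}$.
These maps are all supported in the compact interval $\pi^{-1}(I)$, which gives faithful actions on each of the three manifolds.

\section{Rigidity at the critical exponent} \label{rigidity:sec}

We now prove the other half of Theorem \ref{main}.
Bieri and Strebel \cite[Theorem A4.1]{BieriStrebel} showed that if two intervals have endpoints in $A$ and their lengths are congruent modulo $(\lambda-1)A$,
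then one is mapped onto the other by a piecewise linear homeomorphism with slopes in $\gen{\lambda}$ and breakpoints in $A$.
Set $\Gamma := (\lambda-1)\Z[\lambda]$, which is a dense subgroup of $\R$, and $S := F_\lambda^\circ$.

\begin{lem} \label{extension}
The group $F_\lambda$ is locally moving on $(0,1)$.
If $\gamma(x) = \lambda^k x + v$ with $v \in \Gamma$, and $Q$ is a compact interval such that $Q$ and $\gamma(Q)$ lie in $(0,1)$, then some element of $S$ agrees with $\gamma$ on $Q$.
\end{lem}

\begin{proof}
Let $U \subseteq (0,1)$ be an open interval containing $Q \cup \gamma(Q)$, and enlarge $Q$ slightly so that its endpoints are in $A$.
We have $\gamma(a) - a \in (\lambda-1)A$ for all $a \in A$.
So the criterion above extends $\gamma|_Q$ to an element of $F_\lambda$ whose support has closure in $U$.
Applying this to small translations proves the first assertion.
The second then follows from the commutator construction in Section \ref{prelim:sec}.
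\end{proof}

Suppose for contradiction that $F_\lambda$ has a faithful $C^{1+\alpha}$ action $\phi$ on $M$, where $\alpha := \alpha_\lambda$.
Let $\psi : Y \to (0,1)$ be given by Lemma \ref{semiconj}.

If $\alpha = 1$, choose small elements $0 < \xi < \eta$ of $\Gamma$ with irrational ratio.
Let $f,g \in S$ agree on $[\frac14,\frac12]$ with the translations by $\xi$ and $\eta$.
Then $s = \frac14$ witnesses that $(f,g)$ is an $F$-obstruction, with rotation number $\xi/\eta$.
Lipschitz functions have bounded variation, so $\phi(f)$ and $\phi(g)$ contradict Proposition \ref{no_bv}.

For the rest of the section we assume that $\alpha < 1$.
Note that $\lambda^{-\alpha} = \rho$.
For a Borel set $U \subseteq (0,1)$, let $\mu(U)$ be the Lebesgue measure of $\psi^{-1}(U)$.
This is a Radon measure of full support, which may have atoms.
Our goal is to show that $\mu$ has bounded density on some interval, which is incompatible with Lemma \ref{corner}.

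Equip the torus $\T := (\R \times E)/\Gamma$ with its Haar probability measure.
Multiplication by $\lambda$ is a surjective endomorphism of $\T$, so it preserves this measure.
Let $W$ be a factor of $E$ on which $L$ is multiplication by a number of modulus $\rho$.
The image of $W$ is dense in $\T$.
Indeed, its closure is a nontrivial $\lambda$-invariant subtorus, and $\Q(\lambda)$ has no proper nonzero $\lambda$-invariant rational subspace.

Set $K := [\frac25,\frac35]$ and $K' := [\frac15,\frac45]$.
Since $\Gamma$ is dense in $\R$ and $\T$ is compact, there is a bounded Borel fundamental domain $D \subseteq K \times E$ for $\Gamma$.
For $P \in \T$, let $\sigma(P) \in K$ be the first coordinate of its representative in $D$.
The image of Haar measure under $\sigma$ has bounded density.
Because $D$ is bounded, there is a finite set $\Phi \subseteq \Gamma$ such that, for all $P \in \T$ and all $(x,y)$ of norm at most $1$,
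\begin{equation} \label{charts}
\sigma(\lambda P) \in \lambda\sigma(P) + \Phi \qquad \textrm{and} \qquad \sigma(P+(x,y)) \in \sigma(P) + x + \Phi .
\end{equation}

Let $\gamma$ be one of the finitely many maps $x \mapsto x+v$ or $x \mapsto \lambda x+v$ with $v \in \Phi$.
By Lemma \ref{extension}, some $h \in S$ agrees with $\gamma$ on $K' \cap \gamma^{-1}(K')$.
If $U$ is a nondegenerate interval in this set, then by the mean value theorem $\mu(\gamma U)/\mu(U)$ is the derivative of $\phi(h)$ at a point of $\psi^{-1}(U)$.
So there is a $C$ such that, whenever $U,U' \subseteq V$ are nondegenerate compact intervals with $V \cup \gamma V \subseteq K'$,
\begin{equation} \label{distortion}
\left| \log \frac{\mu(\gamma U)}{\mu(U)} \right| \leq C
\qquad \textrm{and} \qquad
\left| \log \frac{\mu(\gamma U)}{\mu(\gamma U')} - \log \frac{\mu(U)}{\mu(U')} \right| \leq C \mu(V)^\alpha .
\end{equation}

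A \emph{test pair} is a pair $U,U'$ of nondegenerate compact subintervals of $[-1,1]$ which have rational endpoints and equal length.
Set $r_n := \lambda^{-n}/5$ and, given a test pair, define functions on $\T$ by
$$
\Delta_n(P) := \log \frac{\mu(\sigma(P) + r_n U)}{\mu(\sigma(P) + r_n U')}, \qquad
m_n(P) := \mu(\sigma(P) + [-r_n,r_n]).
$$
Each $\Delta_n$ is bounded, since $\mu$ has full support.
In what follows, constants do not depend on $n$ or on the test pair.
Combining (\ref{charts}) and (\ref{distortion}), we obtain
\begin{align}
|\Delta_n(\lambda P) - \Delta_{n+1}(P)| &\leq C m_{n+1}(P)^\alpha, \label{scale} \\
|\Delta_n(P+w) - \Delta_n(P)| &\leq C m_n(P)^\alpha \qquad (w \in E,\ \|w\| \leq 1). \label{slide}
\end{align}
By Fubini's theorem $\int m_n \leq C\lambda^{-n}$, and so Jensen's inequality gives
\begin{equation} \label{jensen}
\epsilon_n := \int_\T m_n^\alpha \leq C \lambda^{-n\alpha} = C\rho^n .
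\end{equation}

\begin{lem} \label{mean}
For each test pair, $\int \Delta_n \to 0$.
\end{lem}

\begin{proof}
Write $U' = U+t$ and $e_n := (r_n t,0)$, and set $\ell_n(P) := \log \mu(\sigma(P) + r_n U)$.
By (\ref{charts}), $\sigma(P+e_n) = \sigma(P) + r_n t + v$ for some $v \in \Phi$.
If $v = 0$, then $\Delta_n(P) = \ell_n(P) - \ell_n(P+e_n)$.
In any case the two sides differ by at most $C$, by the first inequality in (\ref{distortion}).
Now $\ell_n(P) - \ell_n(P+e_n)$ has integral $0$.
Also $v=0$ unless the representative of $P$ lies in $D \setminus (D - e_n)$, and the measure of this set tends to $0$.
\end{proof}

The next lemma is where the value of $\alpha$ is used.

\begin{lem} \label{uniform}
There is a set $X \subseteq \T$ of positive measure such that, for each test pair, $\Delta_n \to 0$ in measure on $X$.
\end{lem}

\begin{proof}
For almost every $P$, the distribution function of $\mu$ has a finite derivative at $\sigma(P)$.
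Where this derivative is positive, $\Delta_n(P) \to 0$.
If this happens on a set of positive measure, we are done.

Otherwise $\lambda^n m_n \to 0$ almost everywhere.
The functions $(\lambda^n m_n)^\alpha$ are bounded in $L^{1/\alpha}$ and $1/\alpha > 1$, so their integrals tend to $0$.
Thus (\ref{jensen}) improves to
\begin{equation} \label{little_o}
\epsilon_n = o(\rho^n).
\end{equation}

Fix $n$ and $w \in W$.
For $k \geq 0$, let $w_k \in W$ satisfy $L^k w_k = w$, so that $\|w_k\| = \rho^{-k}\|w\|$.
Iterating (\ref{scale}) gives
$$
\| \Delta_n(\lambda^k \,\cdot\,) - \Delta_{n+k} \|_1 \leq C \sum_{j>n} \epsilon_j \leq C \rho^n .
$$
Dividing $w_k$ into steps of norm at most $1$ and applying (\ref{slide}) to each gives
$$
\| \Delta_{n+k}(\,\cdot + w_k) - \Delta_{n+k} \|_1 \leq C (1+\rho^{-k}\|w\|)\, \epsilon_{n+k},
$$
and by (\ref{little_o}) the right side tends to $0$ as $k \to \infty$.
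Since $\lambda^k(P+w_k) = \lambda^k P + w$ and multiplication by $\lambda^k$ preserves measure, these two estimates yield
$$
\| \Delta_n(\,\cdot + w) - \Delta_n \|_1 \leq C\rho^n ,
$$
with $C$ independent of $w$.
The left side is a continuous function of $w \in \T$ and $W$ is dense, so the bound holds for all $w \in \T$.
Averaging over $w$, we get $\|\Delta_n - \int \Delta_n\|_1 \leq C\rho^n$.
By Lemma \ref{mean}, $\Delta_n \to 0$ in $L^1$ and we may take $X = \T$.
\end{proof}

It remains to transfer this information from small scales to a fixed scale.

\begin{lem} \label{lipschitz}
There are an interval $V \subseteq (0,1)$ of positive length and a constant $C'$ such that $\mu(U) \leq C'|U|$ for all intervals $U \subseteq V$.
\end{lem}

\begin{proof}
Let $P_n$ $(n \geq 0)$ be a random sequence in $\T$ such that $\lambda P_{n+1} = P_n$ and each $P_n$ is distributed according to Haar measure.
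Such a sequence exists by Kolmogorov's extension theorem.
With $C$ as in (\ref{scale}), the sum $\Sigma := C\sum_{n \geq 1} m_n(P_n)^\alpha$ is almost surely finite by (\ref{jensen}).
When it is finite, (\ref{scale}) shows that for every test pair $\Delta_n(P_n)$ converges to a limit $\Delta_\infty$ with
$$
|\Delta_0(P_0) - \Delta_\infty| \leq \Sigma .
$$

Let $\beta > 0$ be the measure of the set $X$ in Lemma \ref{uniform}.
Given $\delta > 0$ and finitely many test pairs, the probability that $|\Delta_n(P_n)| \leq \delta$ for all of them is at least $\beta - o(1)$.
So with probability at least $\beta$ we have $|\Delta_\infty| \leq \delta$ for all of them.
There are only countably many test pairs.
Hence with probability at least $\beta$, $\Sigma$ is finite and $\Delta_\infty = 0$ for every test pair.

Fix such a sequence and set $V := \sigma(P_0) + [-r_0,r_0]$.
Then $|\Delta_0(P_0)| \leq \Sigma$ for every test pair.
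So if $V$ is divided into $N$ closed intervals of equal length, their measures are within a factor $e^\Sigma$ of each other.
These measures add up to at most $2\mu(V)$, so each is at most $2e^\Sigma \mu(V)/N$.
An interval $U \subseteq V$ of length at most $|V|/N$ is covered by two of the pieces, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence was shown in Section \ref{smoothing:sec}.
For the converse it suffices to exclude $\alpha = \alpha_\lambda$, and we have dealt with the case $\alpha_\lambda = 1$.
In the remaining case, let $V$ be given by Lemma \ref{lipschitz}.
As $\mu$ has no atoms in $V$, the map $\psi$ is injective over $V$.
Let $z$, $p$ and $\kappa$ be given by Lemma \ref{corner} for the interior of $V$, and fix $x > z$ close to $z$.
The numbers
$$
d_n := \mu[z,p^{-n}(x)] = \phi(p)^{-n}(\psi^{-1}(x)) - \psi^{-1}(z)
$$
are positive, and $d_n = O(\kappa^{-n})$ by Lemma \ref{lipschitz}.
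But $\phi(p)$ has derivative $1$ at $\psi^{-1}(z)$, so $d_{n+1}/d_n \to 1$.
This contradiction completes the proof.
\end{proof}

\begin{rem}
Only the restriction of $\phi$ to $S$ was used.
Thus every group between $F_\lambda^\circ$ and $F_\lambda$ has the same critical regularity, including the simple group $F_\lambda^\circ$ itself.
\end{rem}

\section{Some examples} \label{examples:sec}

Suppose that $1 \leq a \leq b$ are integers and that $\lambda > 0$ satisfies $\lambda^2 = b\lambda + a$.
Then $b < \lambda < b+1$, so $\lambda$ is irrational, and its conjugate is $-a/\lambda$.
Hence $\lambda$ is a Pisot number with $\rho = a/\lambda$, and
$$
1 + \alpha_\lambda = 2 - \log_\lambda a .
$$
Taking $a=b=1$ proves Corollary \ref{cleary}.

Winstone \cite[Theorem 1.2.5]{Winstone} found a presentation of $F_\lambda$ for these $\lambda$; it is reproduced in \cite[\S 3.2]{Molyneux}.
Set $n := a+b-1$ and write $u^v := v^{-1}uv$.
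The generators are $x_i$ and $y_i$ for $i \geq 0$, and there are two families of relations.
The first family is
\begin{equation} \tag{$R_{i,j}$}
f_j^{g_i} = f_{j+n} \qquad (i<j, \quad f,g \in \{x,y\}).
\end{equation}
The second consists of a single relation together with all those obtained from it by adding a positive integer to every subscript.

As is remarked in \cite{Molyneux}, this presentation reduces to a finite one.
Here is the reduction.
Use the relations $f_j^{x_0} = f_{j+n}$ for $j \geq 1$ to eliminate the generators with subscript greater than $n$.
Conjugation by $x_0$ then adds $n$ to all positive subscripts.
So a relation in which every subscript exceeds $n$ is a conjugate of the one obtained by lowering its subscripts by $n$.
This leaves finitely many relations in the second family, and finitely many $R_{i,j}$ for each value of $j-i$.
If $j-i > n+1$, then
$$
f_j^{g_i} = \big( f_{j-n}^{x_{i+1}} \big)^{g_i} = f_j^{x_{i+n+1}} = f_{j+n}
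$$
derives $R_{i,j}$ from $R_{i+1,j-n}$, $R_{i,j-n}$, $R_{i,i+1}$ and $R_{i+n+1,j}$.
In each of these the difference of the subscripts is less than $j-i$.
By induction, $F_\lambda$ is finitely presented.

Now suppose that $a \geq 2$.
If $\log_\lambda a$ were rational, then $\lambda^k = a^l$ for some positive integers $k$ and $l$.
Passing to the conjugate would give $\rho^k = a^l > 1$, which is false.
So $\log_\lambda a$ is irrational, and therefore transcendental by the Gelfond--Schneider theorem.
Finally, if $0 < \theta < 1$ and $a := \lceil b^\theta \rceil$, then $\log_\lambda a \to \theta$ as $b \to \infty$.
This proves Corollary \ref{transcendental}.

Hyde and Moore \cite[\S 7]{HM} exhibit an $F$-obstruction in the group of Corollary \ref{translate} for every irrational $\xi \in (0,1)$.
That corollary is therefore an instance of Theorem \ref{obstruction}.

\end{document}
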